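# On the Generic Failure of Analytic Regularity for the Bergman and Szegő Projections in $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $\Omega$ is a bounded pseudoconvex domain in $\mathbb C^2$ whose boundary is real analytic. We write $P$ and $S$ for its Bergman and Szegő projections, formed with Lebesgue measure and surface measure, and $K$ for its Bergman kernel. In terms of the Neumann operators $N$ and $N_b$ on $(0,1)$-forms,
$$P=I-\bar\partial^*N\bar\partial,\qquad S=I-\bar\partial_b^*N_b\bar\partial_b. \tag{1.1}$$
These operators are continuous on $C^\infty$ [K1], [K2]. The Levi form is locally a real analytic function $\lambda\ge0$ on $\partial\Omega$, determined up to a positive factor. Its zeros will be called *weak points*. The notation $f\asymp g$ means that $f/g$ lies between two positive constants.

When there are no weak points, $P$ and $S$ preserve real analyticity [Ta], [Tr1], [G]. Global analytic regularity also holds on some weakly pseudoconvex domains with a transverse symmetry, such as $\{|z|^4+|w|^2<1\}$ [C]. Christ [CH1] found a domain on which $S$ does not preserve $C^\omega(\partial\Omega)$. Tolli [To] found a convex domain, with a single weak point, on which global analytic regularity of $\bar\partial_b$ fails. Christ and Li [CL] showed that $\bar\partial$ and $\bar\partial_b$ nevertheless have global analytic solutions, and they predicted counterexamples for $P$. We know of no published proof of that prediction.

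These counterexamples are specially constructed, and they leave open whether irregularity is exceptional. We show that it is the rule. The first theorem gives a criterion that involves only the size of the Levi form near one point.

**THEOREM 1.1.** *Let $p\in\partial\Omega$. Suppose that there are integers $1\le k\le l$ and a real analytic curve $\gamma\subset\partial\Omega$ through $p$, transverse to the complex tangent space, such that*
$$\lambda(q)\asymp \operatorname{dist}(q,\gamma)^{2k}+|q-p|^{2l}\quad\text{near }p. \tag{1.2}$$
*Then*

*(i) there is $f\in C^\omega(\overline\Omega)$ such that $Pf$ extends holomorphically to no neighborhood of $p$;*

*(ii) there is $f\in C^\omega(\partial\Omega)$ such that $Sf$ is not real analytic at $p$.*

By (1.1), $N$, $N_b$ and the two canonical solution operators then fail to preserve analyticity, both globally and locally at $p$. The local failure agrees with the conjecture of Treves [Tr2].

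Condition (1.2) holds with $k=l$ whenever the lowest order Taylor polynomial of $\lambda$ at the weak point $p$ is positive definite. By the Morse lemma with a parameter, it also holds, with $k=1$, at every isolated weak point where the Hessian of $\lambda$ is nondegenerate on the complex tangent space.

The second theorem is a converse to the positive results for strictly pseudoconvex domains. Domains are topologized by $C^\infty$ convergence of their boundaries.

**THEOREM 1.2.** *Among the bounded pseudoconvex real analytic domains in $\mathbb C^2$ that are not strictly pseudoconvex, an open dense set has the property that (i) and (ii) hold at every weak point.*

*Consequently $\Omega$ is strictly pseudoconvex if and only if the Bergman projection preserves $C^\omega$ on every pseudoconvex real analytic domain sufficiently close to $\Omega$. The same is true for the Szegő projection.*

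**Corollary 1.3.** *Assume (1.2). Then there is $f\in C_0^\infty(\Omega)$ such that $Pf$ does not extend holomorphically past $p$, so condition Q of Bell [B] fails. Moreover, the set of $\zeta\in\Omega$ for which $K(\cdot,\zeta)$ extends past $p$ is pluripolar.*

We do not treat higher dimensions, or isolated weak points that violate (1.2).

Testing regularity on concentrated oscillating data, and relating it to a nonlinear eigenvalue problem, is the scheme of Christ [CH1], [CH2]. The second of those papers solves the analogous problem for operators in two real variables, where the eigenvalue problem is an ordinary differential equation. Here it is a partial differential equation, and two further steps are needed.

First, eigenvalues are obtained as zeros of a Toeplitz determinant, because one coefficient in its asymptotic expansion is singular. The principle is that of Yang and Lee [YL], and is related to the trace method of [PR]. The coefficient is the Liouville action, as in [ZW] and [Kl].

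Second, we return to the boundary by a complex deformation, in the spirit of [S], and a convexity argument. No exponentially accurate approximate solutions are needed.

## 2. Reduction to an equation on the boundary

Assume (1.2). There are holomorphic coordinates $(z,w)$ centered at $p$ in which $\gamma$ is the real $w$-axis and
$$\Omega=\{\operatorname{Im}w>\varphi(x,t)\},\qquad z=x_1+ix_2,\quad t=\operatorname{Re}w,$$
with $\varphi$ divisible by $|z|^2$. To obtain them, straighten $\gamma$, and then change $w$ off $\{z=0\}$ so that it is constant on the Segre varieties of the points of $\{z=0\}$.

We use $q=(x,t)$ as coordinates on $\partial\Omega$. The operators $\Delta$ and $d^cf=f_{x_1}dx_2-f_{x_2}dx_1$ act in $x$ only. The complex tangent space is the kernel of
$$\theta=dt+\alpha,\qquad \alpha=\alpha_z\,dz+\alpha_{\bar z}\,d\bar z=2\operatorname{Im}\frac{\varphi_z\,dz}{1-i\varphi_t}.$$
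Put $L=\partial_z-\alpha_z\partial_t$, so that the CR functions are the solutions of $\bar Lf=0$. Set
$$m=2k+2,\qquad \kappa=k/l\le1,\qquad \omega=(x_1^2+x_2^2)^k+t^{2l}.$$

Give $x$ weight $1$ and $t$ weight $\kappa$, and let $Q$ be the part of $\varphi$ of lowest weight. Its weight is at least $2$, and $\Delta Q\not\equiv0$. Hence $\Delta Q$ is the part of lowest weight of the Levi form $(\partial_1-\alpha_1\partial_t)\alpha_2-(\partial_2-\alpha_2\partial_t)\alpha_1$. Since $\lambda\asymp\omega$,
$$Q(\nu x,\nu^\kappa t)=\nu^mQ(x,t)\quad(\nu>0),\qquad \Delta Q\asymp\omega. \tag{2.1}$$

For real $q$ write $[q]=|x|^m+|t|^{m/\kappa}$. Let $\mathcal F$ be the space of entire functions on $\mathbb C^3$ that satisfy
$$|\Phi_0(q)|\le C\exp\big(-c[\operatorname{Re}q]+C[\operatorname{Im}q]\big)$$
for some $c,C>0$. It is stable under differentiation and under multiplication by Gaussians in $x$. The corresponding space of functions of $t$ alone is nontrivial [GS, Ch. IV] and translation invariant. So for every $t_0\in\mathbb C$, the space $\mathcal F$ contains a function $e^{-(x_1^2+x_2^2)^{m/2}}E(t)$ with $E(t_0)\ne0$.

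Given $\Lambda>0$, $\Phi_0\in\mathcal F$ and a small $\varepsilon>0$, put
$$\tau=\varepsilon^{-m},\qquad \Phi(x,t)=e^{i\Lambda\tau t}\,\Phi_0(x/\varepsilon,t/\varepsilon^\kappa).$$

**Lemma 2.1.** *Suppose that (i) or (ii) of Theorem 1.1 is false. Fix $\Lambda$ and $\Phi_0$. There are constants $c_0,C_0>0$ and a nonvanishing analytic function $b$ near $0$, with $b(0)=1$, having the following property. For each small $\varepsilon$ there is a holomorphic function $u$ on*
$$\mathcal W=\{q+iy\in\mathbb C^3:\ |q|<c_0,\ |y|^2<-c_0\theta_q(y)\}$$
*such that*
$$\bar L(bLu)=\bar L\Phi+O(e^{-\tau/4}), \tag{2.2}$$
$$\log|u(q+iy)|\le C_0\log\tau+C_0\tau\,\frac{|y|^2}{|\theta_q(y)|}. \tag{2.3}$$

**Proof.** All neighborhoods below are independent of $\varepsilon$. Call a family of smooth functions *tame* if each of its $C^j$ norms is bounded by a power of $\tau$.

*Global data.* Regard $\Phi$ as a function near $p$ in $\mathbb C^2=\mathbb R^4$, independent of $\operatorname{Im}w$. In the Szegő case let $f_0=\Phi$. In the Bergman case define $f_0$ by $\partial\Phi\wedge dz=f_0\,dz_1\wedge dz_2$, where $z_1,z_2$ are the ambient coordinates. Then $f_0$ is $O(e^{C\tau})$ in a neighborhood of $p$ in $\mathbb C^4$, and $O(\tau)$ at its real points.

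Multiply $f_0$ by an Ehrenpreis cutoff, equal to $1$ near $p$, whose derivatives of order $j\le\tau$ are bounded by $(C\tau)^j$. The Fourier transform of the product is $O(\tau)$, and is also at most $e^{C\tau}(C\tau/|\xi|)^{\lfloor\tau\rfloor}$. Truncate it to $|\xi|\le C'\tau$, with $C'$ large.

The result is an entire function $f$ that is tame on $\mathbb R^4$, is $O(e^{C\tau})$ on the tube of width $1$ about $\mathbb R^4$, and differs from $f_0$ by $O(e^{-\tau})$ at real points near $p$. By the two constants theorem, $f-f_0=O(e^{-\tau/2})$ in a complex neighborhood of $p$.

Apply Baire's theorem in the Banach space of bounded holomorphic functions on the tube. The hypothesis shows that $Pf$, respectively $Sf$, extends holomorphically to a fixed ball about $p$, with bound $e^{C\tau}$.

*The equation.* We claim that on $\partial\Omega$ near $p$,
$$bLu=\Phi'-F, \tag{2.4}$$
where $u$ is tame, $F$ is holomorphic and $O(e^{C\tau})$ near $p$, and $\Phi'-\Phi=O(e^{-\tau/2})$ in a complex neighborhood.

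In the Szegő case take $\Phi'=f$ and $F=Sf$. Locally $\bar\partial_b^*$ is a nonvanishing multiple of $L$ plus an analytic function. An analytic integrating factor removes the latter, and (2.4) follows from (1.1).

In the Bergman case, (1.1) gives $f-Pf=-\sum\partial v_j/\partial z_j$. Here $v$ is tame and, by the Neumann boundary condition, $\sum v_j\partial_{z_j}$ is tangent to $\partial\Omega$. Thus $\eta=v_2dz_1-v_1dz_2$ satisfies
$$\partial\eta=(f-Pf)\,dz_1\wedge dz_2,\qquad \eta(L)=0\ \text{ on }\partial\Omega.$$
Integration in $w$ produces $\Phi'$ and a holomorphic $F$, with the stated bounds, such that
$$\partial\Phi'\wedge dz=f\,dz_1\wedge dz_2,\qquad \partial F\wedge dz=Pf\,dz_1\wedge dz_2.$$
We start the integral for $F$ inside $\Omega$, so that $F$ is tame on $\overline\Omega$ near $p$. The form $(\Phi'-F)dz-\eta$ is then tame and $\partial$-closed there.

Intersect $\Omega$ with a small ball and round the corner, which contains no weak point. This gives a smooth pseudoconvex domain of finite type. By [K1] and conjugation, our form equals $\partial u$ on that domain, with $u$ tame. Evaluating on $L$ gives (2.4) with $b=1$.

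*Continuation.* Integrating along the complexified field $L$, solve $bLu_1=\Phi'-F$ near $0\in\mathbb C^3$, with $u_1=O(e^{C\tau})$. Then $\overline{u-u_1}$ is a smooth CR function. Near a point of finite type of $\partial\Omega$, every $C^1$ CR function extends holomorphically to the pseudoconvex side [BF]. By Baire's theorem the extension $H$ is defined on a fixed one-sided neighborhood and is $O(e^{C\tau})$.

Therefore $u$ continues holomorphically as
$$u_1(q+iy)+\overline{H\big((z,w)(q-iy)\big)}$$
wherever the argument of $H$ lies in $\Omega$. At that argument $\operatorname{Im}w-\varphi$ equals $-c(q)\theta_q(y)+O(|y|^2)$, with $c(q)>0$. The continuation satisfies (2.4), and hence (2.2).

Let $e$ be a real unit vector with $\theta_q(e)<0$. Then $\zeta\mapsto u(q+\zeta e)$ is holomorphic on an upper half disc of radius $|\theta_q(e)|/C$. It is $O(e^{C\tau})$ there and $O(\tau^C)$ on the diameter. The two constants theorem gives (2.3). ∎

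## 3. Zeros of a Toeplitz determinant

Put $\langle q\rangle=(1+\omega)^{1/2k}$. We say that a function has *order $j$* if, for some $c>0$ and every real $q$, it is holomorphic and $O(\langle q\rangle^j)$ on the polydisc
$$|x'-x|<c\langle q\rangle,\qquad |t'-t|<c\langle q\rangle^\kappa.$$
Then $\partial_x$ lowers orders by $1$, and $\partial_t$ lowers them by $\kappa$.

Let $\chi$ be a small positive multiple of $(x_1^2+x_2^2)e^{-\omega}$, so that $\tilde Q=Q+\chi$ satisfies $\Delta\tilde Q\asymp\langle q\rangle^{2k}$. Define
$$\beta^0=d^c\tilde Q,\qquad v^0=\frac{(-\partial_t\beta^0_2,\ \partial_t\beta^0_1)}{\Delta\tilde Q},\qquad T^0=\partial_t+v^0\cdot\partial_x.$$
This is Moser's vector field for the area forms $d_x\beta^0$. Since $v^0$ has order $1-\kappa$, the flow $\Psi^0_s(x,t)=(\psi_s(x,t),t+s)$ exists for complex $|s|\le c_1$, with $c_1$ small, and $|\partial_x\psi_s-I|\le C|s|$. Cartan's formula gives
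$$\psi_s^*\beta^0(\cdot,t+s)=\beta^0(\cdot,t)+d_x\Theta,\qquad \Theta=\int_0^s(v^0\cdot\beta^0)\circ\Psi^0_{s'}\,ds'.$$
The function $\Theta$ has order $m-\kappa$.

Fix $t\in\mathbb R$, $|s|<c_1$ and $\mu>0$. For functions of $x\in\mathbb R^2$ we use the notation
$$\hat f=f\circ\Psi_s^0(\cdot,t),\qquad \mathcal Gf=e^{-i\mu\Theta}\hat f,\qquad \nabla=\partial_x-i\mu\beta^0(x,t).$$
Let $a$ and $a'$ be the images of $\frac12(1,i)$ and $\frac12(1,-i)$ under $(\partial_x\psi_s)^{-1}$. Put
$$\tilde D=a\cdot\nabla,\quad \tilde D'=a'\cdot\nabla,\qquad D=e^{\mu\hat\chi}\tilde De^{-\mu\hat\chi},\quad D'=e^{-\mu\hat\chi}\tilde D'e^{\mu\hat\chi}.$$
For real $s$,
$$\tilde D\mathcal G=\mathcal G(\partial_{\bar z}+\mu\tilde Q_{\bar z}),\qquad \tilde D'\mathcal G=\mathcal G(\partial_z-\mu\tilde Q_z), \tag{3.1}$$
and the same holds for $D,D'$ with $Q$ in place of $\tilde Q$. On entire functions these identities persist for complex $s$.

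Let $\mathcal H$ be the completion of $C_0^\infty(\mathbb R^2)$ in the norm given by
$$\|u\|_{\mathcal H}^2=\|\nabla u\|^2+\mu\int\Delta\tilde Q\,|u|^2.$$
Put $J=\det\partial_x\psi_s$. Since $\operatorname{div}(Ja)=0$,
$$-\int J(\tilde D\tilde D'u)\,\bar u=\int J\,(a'\cdot\nabla u)(a\cdot\overline{\nabla u})=\big(\tfrac14+O(|s|)\big)\|u\|^2_{\mathcal H}. \tag{3.2}$$
The error is uniform in $t$ and $\mu$. We fix $c_1$ so small that this error, and $\partial_x\psi_s-I$, are less than $1/100$.

By the Lax–Milgram lemma, $J\tilde D\tilde D':\mathcal H\to\mathcal H^*$ is invertible. Consequently
$$\Pi=I-\tilde D'(J\tilde D\tilde D')^{-1}J\tilde D$$
projects $L^2$ onto $\ker\tilde D$ along $\tilde D'\mathcal H$. It is holomorphic in $s$ and uniformly bounded. We shall study
$$\mathcal T=\Pi e^{2\mu\hat\chi}\big|_{\ker\tilde D},\qquad Z=\det\mathcal T.$$

To see that the determinant exists, observe that $\hat z$ is a bi-Lipschitz diffeomorphism of $\mathbb R^2$ onto $\mathbb C$, annihilated by $a\cdot\partial_x$. By (3.1), each element of $\ker\tilde D$ has the form $F(\hat z)\,\mathcal G(e^{-\mu\tilde Q})$ with $F$ entire.

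Let $t$ be bounded, $\mu$ bounded away from zero, and $R\ge1$. If $F$ vanishes to order $j$ at $0$, the Schwarz lemma bounds the norm of this element on $|x|\le R$ by $2^{-j}e^{C\mu R^m}$ times its full norm. On $|x|\ge R$ we have $|e^{2\mu\hat\chi}-1|\le e^{C\mu-cR^2}$. Choose $R^m$ to be a small multiple of $j/\mu$. The singular values of $\mathcal T-I$ then satisfy
$$s_j\le\exp\big(C\mu-c(j/\mu)^{2/m}\big).$$
Thus $Z$ exists and is holomorphic in $s$, and
$$\log|Z|\le\sum\log(1+s_j)\le C\mu^{2+m/2}\le C\mu^m. \tag{3.3}$$

For real $s$, the map $\mathcal G$ conjugates the construction at $(t+s,0)$ to that at $(t,s)$. Hence $Z=Z(t+s,\mu)$, where $Z(\cdot,\mu)$ is holomorphic in the strip $|\operatorname{Im}t|<c_1$. For real $t$, the number $Z(t,\mu)$ is the determinant of the Hermitian form $\int|F|^2e^{-2\mu Q}$ relative to $\int|F|^2e^{-2\mu\tilde Q}$, on entire functions $F(z)$. In particular it is positive.

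**Lemma 3.1.** *(i) If $Z(t+s,\mu)\ne0$, every bounded solution of $DD'u=0$ vanishes.*

*(ii) If $Z(t+s,\mu)=0$, there is $\Phi_0\in\mathcal F$ for which $DD'u=D\mathcal G\Phi_0$ has no bounded solution.*

**Proof.** Let $f\in\mathcal G\mathcal F\subset L^2$, and let $u$ be a bounded solution of $DD'u=Df$. By ellipticity $u$ is smooth. Multiply the equation by $Je^{-2\delta|x|}\bar u$ and integrate, using a cutoff that is then removed. Since $D-\tilde D$ and $D'-\tilde D'$ are bounded, (3.2) gives
$$\|e^{-\delta|x|}u\|_{\mathcal H}^2\le C\|e^{-\delta|x|}u\|^2+C\|f\|^2,\qquad 0<\delta<1.$$
As $\Delta\tilde Q\to\infty$, the first term on the right can be absorbed outside a fixed disc. Letting $\delta\to0$, we find $u\in\mathcal H$.

It follows that $f_1=e^{-\mu\hat\chi}(f-D'u)$ belongs to $\ker\tilde D$, and
$$e^{\mu\hat\chi}f=e^{2\mu\hat\chi}f_1+\tilde D'(e^{\mu\hat\chi}u),\qquad\text{so}\qquad \Pi e^{\mu\hat\chi}f=\mathcal Tf_1.$$
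If $Z\neq0$ and $f=0$, then $f_1=0$ and hence $u=0$. This proves (i).

If $Z=0$, the range of $\mathcal T$ is a proper closed subspace of $\ker\tilde D$. The data $f$ admitting a bounded solution therefore lie in a proper closed subspace of $L^2$. It remains to show that $\mathcal G\mathcal F$ is dense.

Choose $\Phi_0\in\mathcal F$ with $\mathcal G\Phi_0$ nowhere zero. If $f_2\in L^2$ annihilates $\mathcal G\mathcal F$, then
$$n\int f_2\,\mathcal G\Phi_0\;e^{-n(\psi_s(x,t)-\psi_s(x_0,t))^2}\,dx=0$$
for all $n>0$ and $x_0$, the square being the bilinear one. Because $\partial_x\psi_s$ is close to $I$, the left side tends to $\pi f_2\,\mathcal G\Phi_0/J$ at each Lebesgue point $x_0$ as $n\to\infty$. So $f_2=0$. ∎

**Lemma 3.2.** *The set $\mathcal E=\{-\mu^{\kappa/m}\operatorname{Im}t:\ Z(t,\mu)=0\}$ is countable.*

**Proof.** Let $\chi_\nu(x,t)=\nu^{-m}\chi(\nu x,\nu^\kappa t)$. For real $t$, (2.1) and the multiplicativity of relative determinants give
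$$Z(t,\mu)=Z(\nu^\kappa t,\nu^{-m}\mu)\,\det\big(\Pi e^{2\mu(\hat\chi-\hat\chi_\nu)}\big|_{\ker\tilde D}\big).$$
This identity continues to complex $t$. For fixed $(t,\mu)$ and $\nu$ close to $1$, the last operator is close to the identity, so its determinant is nonzero.

Thus any zero can be moved to one with rational $\mu$ without changing $\mu^{\kappa/m}t$. For each $\mu$ there are only countably many zeros. ∎

The existence of zeros rests on the expansion of the weighted Bergman kernel. Let $H$ be smooth and strictly subharmonic on $\mathbb C$. Let $\rho_\mu^H$ be the diagonal of the kernel of the orthogonal projection of $L^2(\mathbb C)$ onto the functions $Fe^{-\mu H}$, with $F$ entire. As $\mu\to\infty$ there is a complete expansion
$$\rho_\mu^H\sim\frac{\mu\,\Delta H}{2\pi}+\frac{\Delta\log\Delta H}{8\pi}+\frac1{48\pi\mu}\,\Delta\Big(\frac{\Delta\log\Delta H}{\Delta H}\Big)+\cdots. \tag{3.4}$$
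At the center of a disc, it is uniform over weights that are bounded in $C^\infty$ of the disc and have $\Delta H$ bounded below there.

The expansion follows from the local construction of [BBS, §2] and the argument of [BBS, §3]. In that argument Hörmander's estimate needs a lower bound for $\Delta H$ only on the support of the data. The coefficients are those of Lu [L], converted from the Kähler volume to Lebesgue measure by absorbing $\log\Delta H$ into the weight. Of the constants, we use only that the third is nonzero.

**Proposition 3.3.** *There are $\Lambda>0$ and $t_0$ with $-c_1<\operatorname{Im}t_0<0$ such that $Z(t_0,\Lambda)=0$.*

**Proof.** Since $Z$ is positive on the real axis, its zeros occur in nonreal conjugate pairs. So suppose that it has no zero in $|t|<c_1$, for any $\mu$.

Differentiating the relative determinant along the weights $Q+\vartheta\chi$ gives, for real $t$,
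$$\log Z(t,\mu)=2\mu\int_0^1\!\!\int\chi\,\rho_\mu^{Q+\vartheta\chi}\,dx\,d\vartheta.$$
For $t>0$ all these weights are strictly subharmonic. Applying (3.4) also to the rescaled weights $R^{-m}(Q+\vartheta\chi)(Rx,t)$ shows that its coefficients and remainders grow at most polynomially in $x$. Hence
$$\log Z(t,\mu)\sim\sum_{j\ge0}e_j(t)\,\mu^{2-j},$$
locally uniformly for $t>0$. Integration by parts gives
$$e_2(t)=\frac1{48\pi}\int\Big(|\partial_x\log\Delta Q|^2-|\partial_x\log\Delta\tilde Q|^2\Big)dx.$$
As $t\to0$, the integral over $|x|\ge1$ stays bounded, and so does the integral of the second term over $|x|\le1$. At $t=0$, Euler's relation gives $|\partial_x\log\Delta Q|\ge2k/|x|$. By Fatou's lemma,
$$e_2(t)\to+\infty\quad\text{as }t\downarrow0. \tag{3.5}$$

On the other hand, $\log Z$ is holomorphic for $|t|<c_1$. By (3.3) and the Borel–Carathéodory inequality, it is $O(\mu^m)$ for $|t|\le3c_1/4$.

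Given $n$, choose finitely many constants $d_i$ such that $G_\mu=\sum d_i\log Z(\cdot,2^i\mu)$ has the expansion $e_2+O(\mu^{-n})$. This is a Vandermonde system. The difference $G_{2\mu}-G_\mu$ is $O(\mu^{-n})$ on $[c_1/4,c_1/2]$ and $O(\mu^m)$ for $|t|\le 3c_1/4$. If $n$ is large, the two constants theorem makes it $O(\mu^{-1})$ for $|t|\le c_1/2$.

Thus $G_{2^j}$ converges uniformly on that disc. Its limit is bounded and equals $e_2$ on $(0,c_1/2]$, contradicting (3.5). ∎

## 4. A complex contact flow

In this section $u$ is the function given by Lemma 2.1. We pass to scaled variables: $(x,t)$ now denotes the point whose original coordinates are $(\varepsilon x,\varepsilon^\kappa t)$. Put
$$h=\varepsilon^{m-\kappa},\qquad B=\{\varepsilon^{2k}\omega\le r_0\},\qquad B'=\{\varepsilon^{2k}\omega\le r_0/2\}.$$
In the original coordinates, $B$ and $B'$ are fixed small neighborhoods of $0$. Orders now refer to $q\in B$, uniformly in $\varepsilon$. In particular the constant $\varepsilon$ has order $-1$.

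Up to constant factors, $\theta$ and $L$ become $dt+h\alpha^\varepsilon$ and $\partial_z-h\alpha^\varepsilon_z\partial_t$. We keep the name $L$ for the latter. The form $\alpha^\varepsilon$ has order $m-1$ and tends to $d^cQ$ locally uniformly in $\mathbb C^3$. With $U=u/\varepsilon$, equation (2.2) reads
$$\bar L(bLU)=\bar L\big(e^{i\Lambda t/h}\Phi_0\big)+O(e^{-\tau/4}). \tag{4.1}$$

Define
$$\beta=\alpha^\varepsilon+d^c\chi,\qquad X_j=\partial_j-h\beta_j\partial_t,\qquad \ell=X_1\beta_2-X_2\beta_1.$$
Then $[X_1,X_2]=-h\ell\,\partial_t$, and
$$\bar L=\tfrac12(X_1+iX_2)+ih\chi_{\bar z}\partial_t,\qquad L=\tfrac12(X_1-iX_2)-ih\chi_z\partial_t. \tag{4.2}$$
For some $\delta>0$ we have $\ell-\Delta\tilde Q=O\big((\varepsilon\langle q\rangle)^\delta\langle q\rangle^{2k}\big)$. Fix $r_0$ so small that $\ell\asymp\langle q\rangle^{2k}$ on $B$, and that $B$ lies well inside the neighborhood in Lemma 2.1.

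With a large constant $\Gamma$ to be chosen, let
$$g=\exp(-\Gamma\varepsilon^{4k}\omega^2),\qquad T=g\,(\partial_t+v_1X_1+v_2X_2),$$
$$v_1=-\frac{\partial_t\beta_2+h^{-1}X_2\log g}{\ell},\qquad v_2=\frac{\partial_t\beta_1+h^{-1}X_1\log g}{\ell}.$$
These formulas say exactly that $[T,X_j]$ lies in the span of $X_1,X_2$. Thus $T$ is the Reeb field of $(dt+h\beta)/g$.

Since $4k\ge m$, the functions $h^{-1}\log g$ and $h^{-1}(g-1)$ have order $m-\kappa$ and tend to $0$ locally uniformly. So $v$ has order $1-\kappa$, and $T\to T^0$.

For small $\varepsilon$, the flow $\Psi_s$ of $T$ exists on $B$ for complex $|s|\le c_1$. Where $\langle q\rangle$ is large, this is because the displacement is $O(\langle q\rangle^{-\kappa})$ relative to the polydisc at $q$. On the remaining compact set it follows from $T\to T^0$.

From $Tx_j=gv_j$ and $Tt=g(1-hv\cdot\beta)$ we obtain
$$\begin{aligned}&x\circ\Psi_s-x&&\text{has order }1-\kappa\text{ and tends to }\psi_s-x,\\ &h^{-1}(t\circ\Psi_s-t-s)&&\text{has order }m-\kappa\text{ and tends to }-\Theta.\end{aligned} \tag{4.3}$$
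The convergence is locally uniform with all derivatives. Write $U_s=U\circ\Psi_s$.

**Lemma 4.1.** *There are $\Gamma$ and $C_1$ with the following property. For $\sigma$ in any compact subset of $(0,c_1)$ and small $\varepsilon$, the set $\Psi_{-i\sigma}(B)$ lies in $\mathcal W$, and*
$$h\log|U_{-i\sigma}|\le C_1\sigma\ \text{ on }B,\qquad h\log|U_{-i\sigma}|\le\Lambda\sigma/2\ \text{ on }B\setminus B'.$$

**Proof.** In the original coordinates, $\varepsilon^{-\kappa}T$ has components $g\varepsilon^{1-\kappa}v_j$ and $g(1-hv\cdot\beta)$. Since $\kappa\le1$, they are bounded by $C\Gamma|g|$, with $C$ independent of $\Gamma\ge1$. Also $\theta(\varepsilon^{-\kappa}T)=g+o(1)$.

In those coordinates $g$ and $\theta$ do not depend on $\varepsilon$, and the flow moves points by $O(\varepsilon^\kappa)$. Hence $\Psi_{-i\sigma}(q)=q'+iy$, with
$$|y|\le C\Gamma g(q)\,\sigma\varepsilon^\kappa,\qquad \theta_{q'}(y)=-(g(q)+o(1))\,\sigma\varepsilon^\kappa.$$
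This point belongs to $\mathcal W$. As $h\tau\varepsilon^\kappa=1$, (2.3) gives
$$h\log|U_{-i\sigma}|\le C\Gamma^2g\,\sigma+o(1).$$
On $B\setminus B'$ we have $g\le e^{-\Gamma r_0^2/4}$, so it suffices to take $\Gamma$ large. ∎

Fix this $\Gamma$, and define
$$V_\varepsilon(\sigma)=\max\Big(\Lambda\sigma,\ h\log\max_B|U_{-i\sigma}|\Big).$$
On compact subintervals of $(0,c_1)$, the function $V_\varepsilon$ is convex for small $\varepsilon$.

Indeed, if $V_\varepsilon(\sigma)>\Lambda\sigma$, the maximum is attained at some $q\in B'$. For small complex $\zeta$, the group law gives
$$h\log|U_{\zeta-i\sigma}(q)|\le V_\varepsilon(\sigma-\operatorname{Im}\zeta),$$
with equality at $\zeta=0$. The left side is subharmonic, so the right side satisfies the local submean inequality at $0$. The same holds trivially if $V_\varepsilon(\sigma)=\Lambda\sigma$. A subharmonic function of $\operatorname{Im}\zeta$ alone is convex.

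**Lemma 4.2.** *Let $\varepsilon\to0$ along a sequence. Let $q_\varepsilon=(x_\varepsilon,t_\varepsilon)\in B'$, $\sigma_\varepsilon\to\sigma\in(0,c_1)$ and $\mu_\varepsilon\to\mu>0$. Let $A_\varepsilon\in\mathbb C$ satisfy $h\log|A_\varepsilon|\ge\Lambda\sigma_\varepsilon$. Suppose that, for some $M$ and all $\sigma'$ in a fixed neighborhood of $\sigma$,*
$$V_\varepsilon(\sigma')\le h\log|A_\varepsilon|+\mu_\varepsilon(\sigma'-\sigma_\varepsilon)+M(\sigma'-\sigma_\varepsilon)^2+Mh. \tag{4.4}$$
*Put $W_\varepsilon=U_{-i\sigma_\varepsilon}/A_\varepsilon$.*

*(i) If $q_\varepsilon\to\infty$, then $W_\varepsilon(q_\varepsilon)\to0$.*

*(ii) Suppose that $q_\varepsilon\to(x_*,t_*)$ and $e^{i\Lambda(t_\varepsilon-i\sigma_\varepsilon)/h}/A_\varepsilon\to c_*$, where $c_*=0$ or $\mu=\Lambda$. Then a subsequence of $W_\varepsilon(\cdot,t_\varepsilon)$ converges locally uniformly to a bounded solution of*
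$$DD'u_0=c_*D\mathcal G\Phi_0,$$
*the operators being taken at $(t,s,\mu)=(t_*,-i\sigma,\mu)$.*

**Proof.** We pass to subsequences without comment.

*Local coordinates.* In case (ii) put $r=1$, $x=y$ and $t=t_\varepsilon+hy_0$. Then
$$X_j\to Y_j=\partial_{y_j}-\beta^0_j(y,t_*)\partial_{y_0}.$$

In case (i) put $r=\langle q_\varepsilon\rangle^{-k}$ and
$$x=x_\varepsilon+ry,\qquad t=t_\varepsilon+h\big(y_0-r\beta(q_\varepsilon)\cdot y\big).$$
Then $rX_j=\partial_{y_j}-r(\beta_j-\beta_j(q_\varepsilon))\partial_{y_0}$. Here $r\beta=O(\langle q_\varepsilon\rangle^{k+1})$. Each derivative in $y$ gains a factor $\langle q_\varepsilon\rangle^{-k-1}$, and each derivative in $y_0$ gains $\langle q_\varepsilon\rangle^{-m}$. So
$$rX_j\to Y_j=\partial_{y_j}-\beta^\infty_j(y)\partial_{y_0},$$
where $\beta^\infty$ is real and linear, with curl $\lim r^2\ell>0$.

In both cases, bounded sets in $(y,y_0)$ lie in $B$ for small $\varepsilon$. Also $hr^{-1}v=O(\varepsilon^{k+1})$, so $hT\to g_*\partial_{y_0}$ for a constant $g_*>0$. In case (ii), $g_*=1$.

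*The frequency.* By (4.4), $|W_\varepsilon|\le e^M$ on $B$. For $q$ in a bounded set of the new coordinates, (4.4) also bounds the holomorphic function
$$\zeta\mapsto e^{-i\mu_\varepsilon\zeta}\,U_{h\zeta-i\sigma_\varepsilon}(q)/A_\varepsilon$$
by $e^{2M}$ on $|\zeta|\le h^{-1/2}$. Cauchy's estimates give
$$(hT-i\mu)W_\varepsilon\to0,\qquad (hT)^2W_\varepsilon=O(1), \tag{4.5}$$
locally uniformly.

*The equation.* The flow commutes with $T$ and preserves the span of the $X_j$. Thus
$$(X_jf)\circ\Psi_s=\sum_ic_{ji}\,X_i(f\circ\Psi_s),$$
where $(c_{ji})$ is the inverse of the matrix $(X_i(x_j\circ\Psi_s))$. This holds for real $s$, and by continuation for complex $s$. By (4.3), $(c_{ji})-I$ has order $-\kappa$.

Write $\partial_t=T/g-v\cdot X$ in (4.2). The pullbacks of $r\bar L$ and $rL$ by $\Psi_{-i\sigma_\varepsilon}$ then converge in $C^\infty_{\rm loc}$. In case (i) their limits are $\frac12(Y_1\pm iY_2)$. In case (ii) they are
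$$a\cdot Y+i\widehat{\chi_{\bar z}}\,\partial_{y_0},\qquad a'\cdot Y-i\widehat{\chi_z}\,\partial_{y_0},$$
which act on $e^{i\mu y_0}u_0(y)$ as $D$ and $D'$. The pullback of $b$ tends to a nonzero constant, equal to $1$ in case (ii).

Pull back the right side of (4.1) and divide by $A_\varepsilon$. The result is uniformly bounded. Indeed, by (4.3), the exponential is at most $|A_\varepsilon|e^{C\langle q\rangle^{m-\kappa}}$, while $\Phi_0$ and its derivatives contribute $O(e^{-c\langle q\rangle^m})$. The limit is $0$ in case (i). By (3.1) and (4.3), it is $c_*e^{i\mu y_0}D\mathcal G\Phi_0$ in case (ii).

*Compactness.* Add a large multiple of $(hT)^2$ to the pullback of $r^2b^{-1}\bar LbL$. The resulting operators are uniformly strongly elliptic on compact sets. By (4.5), they send $W_\varepsilon$ to a locally bounded family. Interior $L^p$ estimates therefore give a subsequence converging in $C^1_{\rm loc}$. By (4.5), the limit is $e^{i\mu y_0/g_*}u_0(y)$, with $u_0$ bounded. This proves (ii).

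In case (i), $u_0$ solves $D_\infty D_\infty^*u_0=0$, where $D_\infty$ is the Cauchy–Riemann operator with a constant positive magnetic field. As in (3.2), $\|D_\infty^*f\|\ge c\|f\|$. Testing the equation against $e^{-2\delta|y|}\bar u_0$ gives
$$\|D_\infty^*(e^{-\delta|y|}u_0)\|\le\delta\,\|e^{-\delta|y|}u_0\|.$$
For $\delta<c$ this forces $u_0=0$. ∎

## 5. Proof of Theorem 1.1

Take $\Lambda$ and $t_0=t_*-i\sigma_*$ from Proposition 3.3. Take $\Phi_0$ from Lemma 3.1(ii), at $(t,s,\mu)=(t_*,-i\sigma_*,\Lambda)$. Suppose that (i) or (ii) of the theorem is false, so that Section 4 applies to these data. We shall show that $V_\varepsilon(\sigma_*)\le\Lambda\sigma_*+O(h)$ along a sequence, and then solve the unsolvable model equation.

**Lemma 5.1.** *Let $\sigma_\varepsilon\to\sigma\in(0,c_1)$ and $\mu_\varepsilon\to\mu>0$, with $\sigma\mu^{\kappa/m}\notin\mathcal E$. Suppose that in a fixed neighborhood of $\sigma$,*
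$$V_\varepsilon(\sigma')\le V_\varepsilon(\sigma_\varepsilon)+\mu_\varepsilon(\sigma'-\sigma_\varepsilon)+M(\sigma'-\sigma_\varepsilon)^2.$$
*Then $V_\varepsilon(\sigma_\varepsilon)\le\Lambda\sigma_\varepsilon+O(h)$.*

**Proof.** Otherwise $(V_\varepsilon(\sigma_\varepsilon)-\Lambda\sigma_\varepsilon)/h\to\infty$ along a subsequence. By Lemma 4.1, $|U_{-i\sigma_\varepsilon}|$ attains its maximum at some $q_\varepsilon\in B'$. Let $A_\varepsilon=U_{-i\sigma_\varepsilon}(q_\varepsilon)$. Then (4.4) holds and $W_\varepsilon(q_\varepsilon)=1$.

By Lemma 4.2(i), the points $q_\varepsilon$ stay bounded. Part (ii), with $c_*=0$, gives a nonzero bounded solution of $DD'u_0=0$. By Lemma 3.1(i), $Z(t-i\sigma,\mu)=0$ for some real $t$. This means that $\sigma\mu^{\kappa/m}\in\mathcal E$, a contradiction. ∎

**Proof of Theorem 1.1.** Along a sequence, the convex functions $V_\varepsilon$ converge locally uniformly on $(0,c_1)$ to a convex function $V$ with $\Lambda\sigma\le V(\sigma)\le C_1\sigma$. Since $V(0+)=0$, we have $V'\ge\Lambda$. So $\sigma V'(\sigma)^{\kappa/m}$ is strictly increasing. By Lemma 3.2, it belongs to $\mathcal E$ for only countably many $\sigma$.

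We first show that $V(\sigma)\equiv\Lambda\sigma$. A convex function has a second order Taylor expansion almost everywhere. If $V\not\equiv\Lambda\sigma$, choose such a point $\sigma$ with $V(\sigma)>\Lambda\sigma$ and $\sigma V'(\sigma)^{\kappa/m}\notin\mathcal E$. For large $M$, the function
$$V(\sigma')-V'(\sigma)(\sigma'-\sigma)-M(\sigma'-\sigma)^2$$
has a strict local maximum at $\sigma$. The same function formed with $V_\varepsilon(\sigma')$ in place of $V(\sigma')$ attains its maximum over a fixed small interval at points $\sigma_\varepsilon\to\sigma$. Lemma 5.1 applies with $\mu=V'(\sigma)$. It gives $V(\sigma)=\Lambda\sigma$, a contradiction.

Next let $\sigma\Lambda^{\kappa/m}\notin\mathcal E$. Let $\sigma_\varepsilon$ maximize
$$V_\varepsilon(\sigma')-\Lambda\sigma'-(\sigma'-\sigma)^2$$
over a compact interval about $\sigma$. By what was just proved, $\sigma_\varepsilon\to\sigma$. Lemma 5.1, with $\mu=\Lambda$, gives
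$$V_\varepsilon(\sigma)-\Lambda\sigma\le V_\varepsilon(\sigma_\varepsilon)-\Lambda\sigma_\varepsilon=O(h).$$
There are such points $\sigma$ on both sides of $\sigma_*$. By convexity, $V_\varepsilon(\sigma')\le\Lambda\sigma'+O(h)$ uniformly near $\sigma_*$.

Thus (4.4) holds with $\sigma_\varepsilon=\sigma_*$, $\mu_\varepsilon=\Lambda$ and $A_\varepsilon=e^{i\Lambda t_0/h}$. Lemma 4.2(ii), with $q_\varepsilon=(0,t_*)$, produces a bounded solution of $DD'u_0=D\mathcal G\Phi_0$. This contradicts the choice of $\Phi_0$. ∎

## 6. Proof of Theorem 1.2

Consider the domains that have at least one weak point, and for which the Hessian of $\lambda$ is positive definite at every weak point. At each such point, (1.2) holds with $k=l=1$.

This class is open among the pseudoconvex domains that are not strictly pseudoconvex. Indeed, the zeros of a nearby Levi form lie near the old zeros, where its Hessian is still positive definite.

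To prove density, let $\Omega$ have a weak point $p$. By [DF], the signed distance to $\partial\Omega$, multiplied by $e^{-C|\zeta|^2}$ with $C$ large, is a defining function $\rho$ whose nearby interior level sets are strictly pseudoconvex. It is real analytic near $\partial\Omega$.

Let $\mathcal B$ be an arbitrarily small ball about $0$ in the space of real polynomials of degree at most $4$ on $\mathbb R^4$. For $H\in\mathcal B$, let $\Omega_H$ be the nearby domain bounded by $\{\rho+H=0\}$. It is strictly pseudoconvex when $H=H_0$ is a small positive constant. It fails to be pseudoconvex for $H$ in an open set containing a small negative multiple of $|\zeta-p|^2$.

Let $\Sigma$ consist of those $H$ for which, at some point of $\partial\Omega_H$,
$$\lambda=0,\qquad d\lambda=0,\qquad \det\operatorname{Hess}\lambda=0.$$
Together with $\rho+H=0$, these conditions define a set of codimension at least $6$ in the space of $4$-jets.

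To verify this, write the boundary as a graph over its tangent plane. Add $|z|^2G$ to the graphing function, with $G(x,t)$ homogeneous of degree $j\le2$. This changes the terms of degree $j$ in $\lambda$ by $\Delta(|z|^2G)$, which is arbitrary, and leaves the lower terms unchanged. So the $2$-jet of $\lambda$ depends submersively on the $4$-jet of the defining function.

The polynomials $H$ realize all variations of a $4$-jet, and the base point varies in $\mathbb R^4$. Hence $\Sigma$ is covered by smooth images of countably many manifolds of dimension at most $\dim\mathcal B-2$. The cone over $\Sigma$ with vertex $H_0$ therefore has measure zero.

We can thus join $H_0$ by a segment that avoids $\Sigma$ to some $H_1\in\mathcal B$ for which $\Omega_{H_1}$ is not pseudoconvex. At the first point of the segment where $\min\lambda=0$, the domain is pseudoconvex and belongs to our class. This proves density.

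The last assertion of the theorem follows, because strict pseudoconvexity is an open condition and implies analytic regularity of $P$ and $S$ [Ta], [Tr1], [G]. ∎

## 7. Proof of Corollary 1.3

We use a device of Bell [B]. Take $f$ from Theorem 1.1(i). By the Cauchy–Kowalevska theorem, there is $v$ near $\partial\Omega$ with zero Cauchy data and $\Delta v=f$, where $\Delta$ is now the Laplacian of $\mathbb R^4$.

Let $\xi$ be a cutoff equal to $1$ near $\partial\Omega$ and supported where $v$ is defined. Since $\xi v\in H^2_0(\Omega)$, the function $\Delta(\xi v)$ is orthogonal to the Bergman space. Thus $f_1=f-\Delta(\xi v)$ belongs to $C_0^\infty(\Omega)$, and $Pf_1=Pf$ does not extend past $p$.

Suppose that $K(\cdot,\zeta)$ extends past $p$ for a nonpluripolar set of $\zeta$. A countable union of pluripolar sets is pluripolar. So there is one ball $B_0$ about $p$ to which it extends for all $\zeta$ in a nonpluripolar set $E$.

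Let $h_1$ be the regularized relative extremal function of $\Omega\cap B_0$ in $B_0$, and $h_2$ that of $E$ in $\Omega$, both with values in $[0,1]$. By the cross theorem for separately holomorphic functions [JP], $K$ extends to
$$\{(z,\zeta)\in B_0\times\Omega:\ h_1(z)+h_2(\zeta)<1\},$$
holomorphically in $(z,\bar\zeta)$.

The supremum of $h_2$ over the support of $f_1$ is less than $1$, and $h_1(z)\to0$ as $z\to p$. Hence $Pf_1=\int K(\cdot,\zeta)f_1(\zeta)\,dV(\zeta)$ extends past $p$, a contradiction. ∎

## References

[B] S. Bell, *Analytic hypoellipticity of the $\bar\partial$-Neumann problem and extendability of holomorphic mappings*, Acta Math. 147 (1981).

[BBS] R. Berman, B. Berndtsson and J. Sjöstrand, *A direct approach to Bergman kernel asymptotics for positive line bundles*, Ark. Mat. 46 (2008).

[BF] E. Bedford and J. E. Fornæss, *Local extension of CR functions from weakly pseudoconvex boundaries*, Michigan Math. J. 25 (1978).

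[C] S.-C. Chen, *Global analytic hypoellipticity of the $\bar\partial$-Neumann problem on circular domains*, Invent. Math. 92 (1988).

[CH1] M. Christ, *The Szegő projection need not preserve global analyticity*, Ann. of Math. 143 (1996).

[CH2] M. Christ, *Analytic hypoellipticity in dimension two*, arXiv:math/9602209.

[CL] M. Christ and S.-Y. Li, *On analytic solvability and hypoellipticity for $\bar\partial$ and $\bar\partial_b$*, arXiv:math/9511204.

[DF] K. Diederich and J. E. Fornæss, *Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions*, Invent. Math. 39 (1977).

[G] D. Geller, *Analytic Pseudodifferential Operators for the Heisenberg Group and Local Solvability*, Princeton, 1990.

[GS] I. M. Gelfand and G. E. Shilov, *Generalized Functions*, Vol. 2, Academic Press, 1968.

[JP] M. Jarnicki and P. Pflug, *Separately Analytic Functions*, EMS, 2011.

[K1] J. J. Kohn, *Boundary behavior of $\bar\partial$ on weakly pseudo-convex manifolds of dimension two*, J. Differential Geom. 6 (1972).

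[K2] J. J. Kohn, *Estimates for $\bar\partial_b$ on pseudoconvex CR manifolds*, Proc. Sympos. Pure Math. 43 (1985); *The range of the tangential Cauchy–Riemann operator*, Duke Math. J. 53 (1986).

[Kl] S. Klevtsov, *Random normal matrices, Bergman kernel and projective embeddings*, arXiv:1309.7333.

[L] Z. Lu, *On the lower order terms of the asymptotic expansion of Tian–Yau–Zelditch*, Amer. J. Math. 122 (2000).

[PR] Pham The Lai and D. Robert, *Sur un problème aux valeurs propres non linéaire*, Israel J. Math. 36 (1980).

[S] J. Sjöstrand, *Analytic wavefront sets and operators with multiple characteristics*, Hokkaido Math. J. 12 (1983).

[Ta] D. S. Tartakoff, *The local real analyticity of solutions to $\Box_b$ and the $\bar\partial$-Neumann problem*, Acta Math. 145 (1980).

[To] F. Tolli, *Failure of global regularity of $\bar\partial_b$ on a convex domain with only one flat point*, Pacific J. Math. 185 (1998).

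[Tr1] F. Treves, *Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\bar\partial$-Neumann problem*, Comm. Partial Differential Equations 3 (1978).

[Tr2] F. Treves, *Symplectic geometry and analytic hypo-ellipticity*, Proc. Sympos. Pure Math. 65 (1999).

[YL] C. N. Yang and T. D. Lee, *Statistical theory of equations of state and phase transitions I*, Phys. Rev. 87 (1952).

[ZW] A. Zabrodin and P. Wiegmann, *Large N expansion for the 2D Dyson gas*, arXiv:hep-th/0601009.
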